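\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{dfn}[theorem]{Definition}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\MGL}{\mathrm{MGL}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\nr}{\mathrm{nr}}
\newcommand{\et}{\text{\rm\'et}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathbb L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\numberwithin{equation}{section}

\begin{document}
\title[Chow groups of complete intersections]{Integral Chow Groups and Unramified Cohomology of Complete Intersections of Large Dimension}
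\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the weak Lefschetz theorem for Chow groups, with integral coefficients, for smooth complete intersections of any fixed multidegree and large dimension over a field of characteristic $0$. If $X\subset\PP^N$ is cut out by $r$ equations of degree at most $d$ and $N\ge r(2d)^{4b+3}$, then $X$ has the motivic cohomology of $\PP^N$ in weights at most $b$. In particular $\CH^i(X)=\Z$ for $i\le b$, and the unramified cohomology of $X$ in degrees at most $b+1$ is that of the ground field. The proof shows that the first obstruction survives over the function field of a large complete intersection, and then removes it by means of chains of two lines.
\end{abstract}
\maketitle

\section{Introduction}
Let $X\subset\PP^N$ be a smooth complete intersection over a field $F$, and let $h$ be the class of a hyperplane section. By the weak Lefschetz theorem, $X$ and $\PP^N$ have the same \'etale cohomology in degrees less than $\dim X$. The corresponding question for algebraic cycles goes back to Hartshorne \cite{Har75}: is $\CH^i(X)=\Z h^i$ when $X$ is large compared with $i$? A companion question is whether the unramified cohomology of $X$ in low degree is reduced to the cohomology of $F$.

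With rational coefficients, Nori \cite{Nor93} and Paranjape \cite{Par94} conjectured a positive answer to the first question for $2i<\dim X$. Paranjape proved it when $i$ and the multidegree are fixed and $N$ is large, and Esnault, Levine and Viehweg \cite{ELV97} obtained an explicit bound. These arguments use a decomposition of a multiple of the diagonal, so they do not determine the torsion. The integral statement is in fact false in the range $2i<\dim X$: some quadrics of dimension $5$ and $6$ have torsion in $\CH^2$ \cite{Kar90}. The integral problem is therefore the asymptotic one. For a fixed multidegree and a fixed $i$, does the torsion in $\CH^i(X)$ disappear when $N$ is large?

The answer has been known only in low codimension. The case $i=1$ is the Grothendieck--Lefschetz theorem. For quadrics, Karpenko treated $i=2$ and $i=3$ in \cite{Kar90} and \cite{Kar95}, and Kahn, Rost and Sujatha \cite{KRS98} studied unramified cohomology up to degree $4$. For equations of higher degree, the results known to us concern codimension $2$ and degree $3$. For example, the third unramified cohomology group is universally trivial for complex cubic fourfolds (Voisin \cite{Voi15}) and for complex Fano hypersurfaces of dimension at least $5$ (Colliot-Th\'el\`ene \cite{CT15}).

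This article solves the asymptotic problem in characteristic $0$, for all multidegrees and all codimensions. It adds nothing to the rational conjecture outside the range of \cite{ELV97}.

The starting point is an idea from Barry's paper \cite{Bar14} and Merkurjev's appendix to it. There, an obstruction lying in $\CH^2(Y)$ is shown to survive over the function field of a large quadric $X$, by comparing $Y$, $X\times Y$ and $Y_{F(X)}$. One may then give rational points to large quadrics without losing the obstruction. Barry uses this to construct indecomposable algebras; we use it to prove a vanishing theorem. In Section \ref{sec:ext} we show that the first obstruction to the Lefschetz property survives over the function field of any large complete intersection. So we may assume that our variety has a rational point. In Section \ref{sec:lines} we join two points by a chain of two lines. The middle points of these chains again form a variety defined by few equations, and this gives an induction on the cohomological degree.

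\subsection*{Statement of main results}
We write $H^{a,j}(X,A)$ for motivic cohomology of degree $a$ and weight $j$ with coefficients in $A$. Thus $H^{2j,j}(X,\Z)=\CH^j(X)$.

\begin{theorem}\label{thmA}
Let $F$ be a field of characteristic $0$ and let $b\ge1$. Let $X\subset\PP^N_F$ be a smooth complete intersection of $r\ge 1$ hypersurfaces whose degrees lie between $2$ and $d$. Assume that
\begin{equation}\label{bound}
N\ge r(2d)^{4b+3}.
\end{equation}
Then the restriction map $H^{a,j}(\PP^N_F,\Z)\to H^{a,j}(X,\Z)$ is an isomorphism for all $a$ and all $j\le b$. In particular, $\CH^i(X)=\Z h^i$ for $i\le b$.
\end{theorem}

\begin{theorem}\label{thmB}
Under the hypotheses of Theorem \ref{thmA}, the map
\[
H^n(F,\mu_\ell^{\otimes(n-1)})\longrightarrow H^n_{\nr}(F(X)/F,\mu_\ell^{\otimes(n-1)})
\]
is an isomorphism for all integers $\ell\ge1$ and $1\le n\le b+1$.
\end{theorem}

The variety $X$ is not assumed to be general or to have a rational point. For fixed $b$, the bound \eqref{bound} is linear in $r$ and polynomial in $d$. We do not claim that it is optimal, but exponential growth in $b$ cannot be avoided (Remark \ref{rem:sharp}).

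Unramified classes on degenerations of hypersurfaces are a main tool for disproving stable rationality; see \cite{Sch19} and \cite{BBPZ26}. Theorem \ref{thmB} shows that on the smooth hypersurfaces of a given degree, a nonconstant unramified class must have a degree that tends to infinity with the dimension. This remains true after any extension of the ground field.

\section{Notations and preliminaries}
All fields have characteristic $0$. Smooth varieties are quasi-projective, and they may be empty or reducible. Until the end of Section \ref{sec:lines} we fix a prime $p$ and integers $b\ge1$ and $d\ge2$. When no coefficients are displayed, they are $\Z/p$.

We use the standard properties of the motivic cohomology of a smooth variety $Y$, namely homotopy invariance, localization and continuity (\cite{MVW06}, \cite{Blo94}). The group $H^{a,j}(Y,A)$ vanishes if $j<0$ or $a>2j$. It is unchanged when a closed subset of codimension greater than $j$ is removed from $Y$. By the norm residue theorem \cite{Voe11}, there is an isomorphism
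\begin{equation}\label{BL}
\Z/\ell(j)\simeq\tau_{\le j}R\alpha_*\mu_\ell^{\otimes j},
\end{equation}
where $\alpha$ is the map from the \'etale site to the Zariski site. In particular $H^{a,j}(Y)=0$ for $a<0$.

Let $Y\to T$ be a smooth morphism of smooth varieties. We denote by $H^{a,j}(Y/T)$ the cohomology of the cone of the pull-back map, so that the sequence
\begin{equation}\label{les}
\cdots\to H^{a,j}(T)\to H^{a,j}(Y)\to H^{a,j}(Y/T)\to H^{a+1,j}(T)\to\cdots
\end{equation}
is exact. We write $H^{a,j}(Y/F)$ if $T=\Spec F$. These groups vanish unless $-1\le a\le 2j$.

Filter Bloch's cycle complexes of $T$ and $Y$ by the codimension in $T$ of the image of the support. By localization, the graded pieces are direct sums of cycle complexes of the fibers. We obtain a spectral sequence
\begin{equation}\label{ss}
E_1^{s,a-s}=\bigoplus_{t\in T^{(s)}}H^{a-2s,\,j-s}(Y_t/F(t))\Longrightarrow H^{a,j}(Y/T),
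\end{equation}
where $T^{(s)}$ is the set of points of codimension $s$. It exists with integral coefficients as well.

\begin{dfn}
A smooth $F$-variety $U$ is \emph{$q$-connected} if $H^{a,j}(U_E/E)=0$ for every field extension $E/F$, every $a<q$ and every $j\le b$.
\end{dfn}

Every $U$ is $(-1)$-connected. If $U$ is $(2b+1)$-connected, then $H^{a,j}(F)\to H^{a,j}(U)$ is an isomorphism for all $a$ and all $j\le b$.

\begin{lemma}\label{lem:fib}
Let $Y\to T$ be a smooth morphism of smooth varieties whose fibers over all scheme points are $q$-connected, and let $j\le b$.
\begin{enumerate}
\item One has $H^{a,j}(Y/T)=0$ for $a<q$.
\item The map $H^{q,j}(T)\to H^{q,j}(Y)$ is injective.
\item If $T$ is irreducible, the map $H^{q,j}(Y/T)\to H^{q,j}(Y_{F(T)}/F(T))$ is injective.
\end{enumerate}
\end{lemma}
\begin{proof}
In \eqref{ss}, all terms with $a<q$ vanish, and so do those with $a=q$ and $s>0$. This gives (1) and (3). Statement (2) follows from (1) and \eqref{les}.
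\end{proof}

\section{Scalar extension to the function field of a complete intersection}\label{sec:ext}
The goal of this section is Proposition \ref{prop:inj}, which plays the role of the injectivity theorems in the appendix to \cite{Bar14}. As in Voevodsky \cite{Voe03} and Orlov--Vishik--Voevodsky \cite{OVV07}, we control the \v Cech simplicial scheme of a variety by means of the cobordism classes of its subvarieties. The topological model for Proposition \ref{prop:cech} is Bousfield's theorem \cite{Bou82} that a space which is acyclic for a Morava $K$-theory of large height has no reduced mod $p$ homology in low degrees.

We work in the stable motivic homotopy category of $F$, and we identify pointed spaces with their suspension spectra. We denote by $f_i$ and $s_i$ the effective covers and the slices. They commute with homotopy colimits and with extension of the ground field. Connectivity refers to Morel's homotopy $t$-structure \cite{Mor05}: a spectrum is $k$-connective if its homotopy sheaves $\pi_{a,w}$ vanish for $a-w<k$.

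For a complex $\Lambda$ of abelian groups, put $\Lambda\langle i\rangle=\Lambda\otimes\Sigma^{2i,i}H\Z$. The zero slice of the sphere is $H\Z$ \cite{Voe04}, and $\pi_{*,0}H\Z$ is $\Z$ in degree $0$. Hence $\Lambda\mapsto\Lambda\langle i\rangle$ is a fully faithful functor on the derived category of abelian groups.

Let $\LL=\bigoplus_m\LL_m=\MU_{2*}$ be the Lazard ring. We need the following three known results.

\begin{theorem}\label{thm:known}\
\begin{enumerate}
\item \textup{(Hopkins--Morel, Hoyois \cite{Hoy15}, Spitzweck \cite{Spi10})} The spectrum $\MGL$ is effective, $\MGL_{2i,i}(F)=\LL_i$ and $s_i\MGL=\LL_i\langle i\rangle$. The spectrum $f_i\MGL$ is $i$-connective.
\item \textup{(Voevodsky \cite[\S3]{Voe10}; see also \cite{HKO17}, \cite{RO08})} Let $K_0$ be the motivic Eilenberg--Mac Lane space $K(\Z/p(j),2j)$. Then $H\Z/p\wedge K_0$ is a direct sum of spectra $\Sigma^{a,i}H\Z/p$ with $a\ge2i\ge0$.
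\item \textup{(Ravenel--Wilson \cite{RW80}; \cite[Appendix]{JW85} for $p=2$)} Let $k\ge1$. The annihilator of the fundamental class in $\widetilde{\MU}_k(K(\Z/p,k))$ is the ideal $(p,v_1,\dots,v_{k-1})$ of $\LL$.
\end{enumerate}
\end{theorem}

The ideal in (3) lies in the kernel of every homomorphism $\LL\to\mathbb F_p$ that classifies a formal group law of height at least $k$. We fix a homomorphism
\[
\theta\colon\LL\longrightarrow\mathbb F_p
\]
classifying a law of height $2b+1$.

Fix a weight $j$ with $0\le j\le b$, and put $K_e=K(\Z/p(j),2j+e)$ for $e\ge0$. The space $K_{e+1}$ is the classifying space of $K_e$. It therefore has a filtration with quotients
\begin{equation}\label{bar}
\Sigma^sK_e^{\wedge s},\qquad s\ge1,
\end{equation}
where $\Sigma$ is the simplicial suspension. For $e\ge1$, let $D_e$ be the cofiber of the canonical map $\Sigma^{e-1}K_1\to K_e$.

Call an effective spectrum $E$ \emph{$e$-admissible} if the following conditions hold for every $i\ge0$:
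\begin{itemize}
\item[(a)] $s_iE\simeq\Lambda_i(E)\langle i\rangle$ for a complex $\Lambda_i(E)$ whose homology vanishes in degrees less than $e$, and each of whose homology groups is killed by a power of $p$;
\item[(b)] $f_iE$ is $(i+e)$-connective.
\end{itemize}
This property is stable under extensions and under $\Sigma^{2k,k}$ for $k\ge0$.

\begin{lemma}\label{lem:adm}
For $e\ge1$, the spectrum $\MGL\wedge K_e$ is $e$-admissible and the spectrum $\MGL\wedge D_e$ is $(e+2)$-admissible.
\end{lemma}
\begin{proof}
We treat $H\Z/p$, $H\Z$ and $\MGL$ in turn.

Let $\cT_e$ be the class of spectra generated under homotopy colimits and extensions by the $\Sigma^{2i+e,i}H\Z/p$ with $i\ge0$. Checking on generators, we see that every member of $\cT_e$ satisfies (a) and (b), except possibly for the bound on the torsion. If $T\in\cT_e$ and $H\Z/p\wedge K\in\cT_{e'}$, then $T\wedge K\in\cT_{e+e'}$. Theorem \ref{thm:known}(2) and \eqref{bar} therefore give, by induction on $e$,
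\[
H\Z/p\wedge K_e^{\wedge k}\in\cT_{ke}\qquad(k\ge1).
\]
The cofiber of $\Sigma K_e\to K_{e+1}$ involves only the terms $s\ge2$ of \eqref{bar}. Its smash product with $H\Z/p$ thus lies in $\cT_{2e+2}$, which is contained in $\cT_{e+3}$ when $e\ge1$. It follows that $H\Z/p\wedge D_e\in\cT_{e+2}$. The same filtrations show that $K_e$ is $e$-connective and that $D_e$ is $(e+2)$-connective.

Now let $e\ge 1$. The diagonal and the group law of $K_e$ make the stable endomorphisms of $(K_e)_+$ into a ring under convolution. Its unit $1$ is given by the constant map. The identity map is $1+\eta$, where $\eta$ is the projector onto the summand $K_e$. Since $K_e$ has exponent $p$, we have $(1+\eta)^p=1$. Hence $p\eta\in\eta^2\Z[\eta]$, and $p^c\eta\in\eta^{c+1}\Z[\eta]$ for all $c$. The convolution power $\eta^k$ factors through $K_e^{\wedge k}$. Consequently:
\begin{equation}\label{conv}
p^c\cdot\mathrm{id}_{K_e}\text{ is a sum of stable maps factoring through spaces }K_e^{\wedge k}\text{ with }k>c.
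\end{equation}
As $K_e^{\wedge k}$ is $k$-connective, we get $K_e[1/p]=0$. Therefore
\[
H\Z\wedge K_e^{\wedge k}\simeq\operatorname{hocolim}_c\,\Sigma^{-1}H\Z/p^c\wedge K_e^{\wedge k}\in\cT_{ke-1}.
\]
Put $E=H\Z\wedge K_e$. The last formula and \eqref{conv} show that each homology group of $\Lambda_i(E)$ is killed by a power of $p$. The homology of $\Lambda_i(E)$ vanishes below degree $e-1$. In degree $e-1$ it is $p$-divisible, because $E/p\in\cT_e$, so it is zero there too. This proves (a) for $E$. For (b), note that $f_iE$ is an extension of $s_iE$ by $f_{i+1}E$. The first is $(i+e)$-connective by (a), and the second is $(i+e)$-connective because $E\in\cT_{e-1}$. So $H\Z\wedge K_e$ is $e$-admissible. The space $D_e$ inherits from $K_1$ and $K_e$ both the relation $D_e[1/p]=0$ and the bound on the torsion. The same argument then shows that $H\Z\wedge D_e$ is $(e+2)$-admissible.

Finally, fix $i$. By Theorem \ref{thm:known}(1), the spectrum $f_{i+1}\MGL\wedge K_e$ is $(i+1)$-effective and $(i+1+e)$-connective. The cofiber of its map to $\MGL\wedge K_e$ is a finite extension of spectra $\Sigma^{2k,k}H\Z\wedge K_e$ with $k\ge0$, so it is $e$-admissible. Conditions (a) and (b) for $\MGL\wedge K_e$ at the index $i$ follow. The proof for $D_e$ is the same.
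\end{proof}

Let $e\ge1$, $C=\MGL\wedge K_e$ and $\Lambda_i=\Lambda_i(C)$. The orientation of $H\Z/p$ and the tautological class of $K_e$ give a map
\[
\iota\colon C\longrightarrow\Sigma^{2j+e,j}H\Z/p.
\]
On $j$-th slices it induces a homomorphism $\iota\colon H_e(\Lambda_j)\to\Z/p$. An element $v\in\LL_m$ gives a map $\Sigma^{2m,m}C\to C$, and hence a map $v\colon\Lambda_j\to\Lambda_{j+m}$.

\begin{lemma}\label{lem:char}
Let $v\in\LL_m$ satisfy $\theta(v)\ne0$. There exist $c\ge1$ and a homomorphism $\varphi\colon H_e(\Lambda_{j+m})\to\Z/p^c$ such that $\varphi\circ v$ is the composite of $\iota$ with the inclusion $\Z/p\to\Z/p^c$.
\end{lemma}
\begin{proof}
Since $\MGL\wedge D_e$ is $(e+2)$-admissible, the map $\Sigma^{e-1}K_1\to K_e$ identifies $H_1(\Lambda_i(\MGL\wedge K_1))$ with $H_e(\Lambda_i)$. This identification is compatible with $v$ and $\iota$, so we may assume $e=1$. All our objects are obtained by base change from $\Q$, and base change does not alter the complexes $\Lambda_i$. So we may also assume $F=\Q$.

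The spectrum $f_{i+1}C$ is $(i+2)$-connective. Hence
\[
\pi_{2i+1,i}(C)=\pi_{2i+1,i}(f_iC)\simeq\pi_{2i+1,i}(s_iC)=H_1(\Lambda_i).
\]
Complex realization sends $\MGL$ to $\MU$, and it sends $H\Z/p$ to the topological Eilenberg--Mac Lane spectrum (see \cite{Lev14}). The tautological class maps the realization of $K_1$ to $K(\Z/p,2j+1)$. We obtain homomorphisms
\[
H_1(\Lambda_i)\longrightarrow\widetilde{\MU}_{2i+1}(K(\Z/p,2j+1))
\]
that commute with the action of $\LL$. For $i=j$, the target is $\Z/p$, generated by the fundamental class $\gamma$, and the homomorphism is $\iota$.

Since $2j+1\le2b+1$ and $\theta(v)\ne0$, Theorem \ref{thm:known}(3) gives $v\gamma\ne0$. This is an element of order $p$ in a finite abelian $p$-group. For large $c$, some homomorphism from that group to $\Z/p^c$ sends $v\gamma$ to $p^{c-1}$. Its pull-back to $H_1(\Lambda_{j+m})$ is the required $\varphi$.
\end{proof}

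For a smooth variety $X$, let $\cX$ be the \v Cech simplicial scheme, with terms $X^{s+1}$. Let $\widetilde\cX$ be the cofiber of $\cX_+\to(\Spec F)_+$. The space $\widetilde\cX\wedge X_+$ is contractible.

\begin{proposition}\label{prop:cech}
Let $X\subset\PP^N_F$ be a smooth complete intersection of $r$ hypersurfaces of degrees at most $d$, with $N\ge rd^{2b+1}$. Then $\widetilde H^{a,j}(\widetilde\cX)=0$ for all $a$ and all $j\le b$.
\end{proposition}
\begin{proof}
We first find a suitable cobordism class on $X$. Let $d_1,\dots,d_r$ be the degrees. The class of $X$ in $\MGL^{2*,*}(\PP^N)=\LL[t]/(t^{N+1})$ is $\prod_i[d_i](t)$, where $[d_i]$ denotes multiplication by $d_i$ in the universal formal group law. After applying $\theta$, this series has order
\[
D=\sum_ip^{(2b+1)\operatorname{ord}_p(d_i)}\le rd^{2b+1}\le N.
\]
Put $m=D-r$, and let $v\in\LL_m$ be the push-forward to $\Spec F$ of $t^{N-D}\prod_i[d_i](t)$. The push-forward of $t^N$ is $1$, so $\theta(v)\ne0$. Geometrically, $v$ is the class of a linear section of $X$. By Poincar\'e duality, the map $v\colon S^{2m,m}\to\MGL$ therefore factors through $\MGL\wedge X_+$. Since $\widetilde\cX\wedge X_+$ is contractible, the map
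\begin{equation}\label{vzero}
v\wedge\mathrm{id}\colon\Sigma^{2m,m}\widetilde\cX\longrightarrow\MGL\wedge\widetilde\cX\quad\text{is zero.}
\end{equation}

Suppose that the proposition is false. Choose first $j\le b$ minimal, and then $a$ minimal, such that $\widetilde H^{a,j}(\widetilde\cX)$ contains an element $x\ne0$. This is possible because these groups vanish for $j<0$ and for $a<0$. Choose $k\ge0$ and $e\ge1$ with $a+k=2j+e$, and put $\cY=\Sigma^k\widetilde\cX$. The class $x$ is represented by a map of pointed spaces $\cY\to K_e$. Composing with the unit of $\MGL$, we get a stable map
\[
g\colon\cY\longrightarrow C=\MGL\wedge K_e
\]
with $\iota\circ g=x$. By \eqref{vzero}, $v\circ\Sigma^{2m,m}g=0$.

We claim that
\begin{equation}\label{orth}
\Hom(\cY,\Lambda\langle i\rangle)=0\qquad\text{for }i<j,
\end{equation}
whenever $\Lambda$ is a shift of one of the complexes $\Lambda_{i'}(C)$. Such a complex is the direct sum of its shifted homology groups. The corresponding direct sum of spectra is also their product, since the homology of $\Lambda$ is bounded below and the motivic cohomology of a smooth variety in a given weight vanishes in large degrees. Each homology group is a finite extension of $\mathbb F_p$-vector spaces. For such a vector space $A$, the first quadrant spectral sequence of $\cX$ gives $\widetilde H^{*,i}(\widetilde\cX,A)=A\otimes\widetilde H^{*,i}(\widetilde\cX)$. This is zero by the choice of $j$, and the claim follows.

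Since $C$ is effective, the cofiber of $f_iC\to C$ is a finite extension of the slices $s_{i'}C$ with $i'<i$. By \eqref{orth}, the two maps
\begin{align*}
\Hom(\cY,f_jC)&\longrightarrow\Hom(\cY,C),\\
\Hom(\Sigma^{2m,m}\cY,f_{j+m}C)&\longrightarrow\Hom(\Sigma^{2m,m}\cY,C)
\end{align*}
are bijective. Let $g'\colon\cY\to f_jC$ be the lift of $g$. The composite of $\Sigma^{2m,m}g'$ with $v\colon\Sigma^{2m,m}f_jC\to f_{j+m}C$ lifts the zero map, so it is zero. Passing to slices and desuspending, we find that the composite
\[
\cY\longrightarrow\Lambda_j\langle j\rangle\stackrel{v}{\longrightarrow}\Lambda_{j+m}\langle j\rangle
\]
is zero.

The complexes $\Lambda_i$ have no homology below degree $e$. Hence, for any abelian group $A$, morphisms $\Lambda_i\to A[e]$ are the same as homomorphisms $H_e(\Lambda_i)\to A$. Compose the zero map above with the morphism $\Lambda_{j+m}\to(\Z/p^c)[e]$ given by Lemma \ref{lem:char}. The result is the image of $x$ in $\widetilde H^{a,j}(\widetilde\cX,\Z/p^c)$, which is therefore zero. So $x$ is the boundary of an element of $\widetilde H^{a-1,j}(\widetilde\cX,\Z/p^{c-1})$. That group vanishes by the choice of $a$. Thus $x=0$, a contradiction.
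\end{proof}

\begin{proposition}\label{prop:inj}
Let $X$ be as in Proposition \ref{prop:cech}, and let $U$ be a $q$-connected smooth $F$-variety. For $j\le b$, the scalar extension map
\[
H^{q,j}(U/F)\longrightarrow H^{q,j}(U_{F(X)}/F(X))
\]
is injective.
\end{proposition}
\begin{proof}
Note that $X$ is geometrically integral, being a smooth complete intersection of positive dimension.

Let $Y$ be any smooth variety. Filter the cycle complexes of $Y$ and of all the $Y\times X^{s+1}$ by codimension in $Y$, as in \eqref{ss}. The graded pieces are direct sums indexed by points $y\in Y$. Their cohomology is uniformly bounded below, so totalization over $s$ commutes with these sums. Proposition \ref{prop:cech}, applied over each field $F(y)$, now shows that $H^{a,j}(Y)\to H^{a,j}(Y\times\cX)$ is an isomorphism for all $a$.

We apply this to $Y=U$ and to $Y=\Spec F$, and we take cones. This gives a spectral sequence
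\[
E_1^{s,t}=H^{t,j}(U\times X^{s+1}/X^{s+1})\Longrightarrow H^{s+t,j}(U/F).
\]
By Lemma \ref{lem:fib}(1), its terms with $t<q$ vanish. Hence $H^{q,j}(U/F)$ embeds in $H^{q,j}(U\times X/X)$. By Lemma \ref{lem:fib}(3), the latter group embeds in $H^{q,j}(U_{F(X)}/F(X))$.
\end{proof}

\section{Chains of two lines}\label{sec:lines}
Our induction passes through singular complete intersections, so we measure their singularities in the manner of Birch \cite{Bir62}. Let $V$ be an $F$-vector space of dimension $n$, viewed as an affine space. A \emph{system} on $V$ is a family $f=(f_1,\dots,f_r)$ of forms of degrees $d_i$, where $r\ge1$ and $1\le d_i\le d$.

Let $S(f)\subset V$ be the union of the origin and of the locus where the differentials $df_1,\dots,df_r$ are linearly dependent. It is a closed cone. Put
\[
\rho(f)=n-\dim S(f),\qquad U(f)=\{f_1=\dots=f_r=0\}\setminus S(f).
\]
We call $\rho(f)$ the \emph{rank} of $f$. It does not change under field extensions. The variety $U(f)$ is smooth, and it has pure dimension $n-r$ if it is not empty.

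Expand
\begin{equation}\label{taylor}
f_i(sx+y)=\sum_{k=0}^{d_i}s^kf_{i,k}(x;y),
\end{equation}
so that $f_{i,k}$ has degree $k$ in $x$ and degree $d_i-k$ in $y$. For a point $(x,z)$ of $V\times V$, let $g_{x,z}$ be the system in the variable $y$ that consists of the forms
\[
f_i(y),\qquad f_{i,k}(x;y),\qquad f_{i,k}(z;y)\qquad(1\le i\le r,\ \ 1\le k<d_i).
\]
It is defined over the residue field of $(x,z)$, and it has $r'=\sum_i(2d_i-1)\le(2d-1)r$ members. If $x$ and $z$ are zeros of $f$, then $y$ is a zero of $g_{x,z}$ exactly when $f$ vanishes on the span of $x,y$ and on the span of $z,y$.

\begin{lemma}\label{lem:rank}
There is a closed subset $B\subset V\times V$ of codimension greater than $2r+b$ such that
\[
\rho(g_{x,z})\ge\rho(f)-(2d+1)r-b\qquad\text{for all }(x,z)\notin B.
\]
\end{lemma}
\begin{proof}
Put $\rho=\rho(f)$, and let $\Delta\subset V^3$ be the closed set of triples $(x,z,y)$ with $y\in S(g_{x,z})$. We show that
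\begin{equation}\label{dimDelta}
\dim\Delta\le3n-\rho+r'.
\end{equation}
For this we may assume that $F$ is algebraically closed. The part of $\Delta$ where $y=0$ has dimension $2n\le3n-\rho$.

Let $\lambda=(\lambda_i,\lambda'_{i,k},\lambda''_{i,k})$ be a nonzero vector of $F^{r'}$. Let $\Delta_\lambda$ be the zero set of the polynomial map $\sum_i\Psi_i\colon V^3\to V^*$, where
\[
\Psi_i=\lambda_i\,df_i(y)+\sum_{k=1}^{d_i-1}\bigl(\lambda'_{i,k}\,d_yf_{i,k}(x;y)+\lambda''_{i,k}\,d_yf_{i,k}(z;y)\bigr).
\]
The sets $\Delta_\lambda$ form an algebraic family that covers the rest of $\Delta$. So it is enough to prove that $\dim\Delta_\lambda\le3n-\rho$.

The map $\Psi_i$ is homogeneous of degree $d_i-1$. Let $\delta$ be the largest degree $d_i$ such that $\lambda$ has a nonzero coordinate with first index $i$, and put $\Psi=\sum_{d_i=\delta}\Psi_i$. Let $Z$ be the zero set of $\Psi$, which is a cone or is empty. If $\delta=1$, then $\Delta_\lambda=Z$. If $\delta>1$, the points at infinity of $\Delta_\lambda$ lie in $\PP(Z)$. In both cases $\dim\Delta_\lambda\le\dim Z$.

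Following Birch, we bound $\dim Z$ by restricting to a diagonal. Differentiate \eqref{taylor} with respect to $y$, and then set $x=\alpha y$. The left side becomes $(s\alpha+1)^{d_i-1}df_i(y)$. Comparing coefficients of $s^k$, we obtain
\[
\Psi(\alpha y,\beta y,y)=\sum_{d_i=\delta}P_i(\alpha,\beta)\,df_i(y),
\]
where
\[
P_i(\alpha,\beta)=\lambda_i+\sum_{k=1}^{\delta-1}\binom{\delta-1}{k}\bigl(\lambda'_{i,k}\alpha^k+\lambda''_{i,k}\beta^k\bigr).
\]
Since the characteristic is $0$, one of the polynomials $P_i$ is nonzero. Choose $\alpha,\beta\in F$ at which it does not vanish. The subspace $\{(\alpha y,\beta y,y)\}$ has codimension $2n$ in $V^3$, and it meets $Z$ only in points with $y\in S(f)$. Every component of $Z$ contains the origin. Hence $\dim Z\le2n+\dim S(f)=3n-\rho$, which proves \eqref{dimDelta}.

Put $\rho'=\rho-(2d+1)r-b$. Let $B$ be the closure of the constructible set of points $(x,z)$ over which the fiber of $\Delta$ has dimension greater than $n-\rho'$. By \eqref{dimDelta},
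\[
\dim B<(3n-\rho+r')-(n-\rho')\le2n-2r-b.\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:conn}
Let $q\ge-1$, and let $f$ be a system of $r$ forms over $F$ such that
\[
\rho(f)\ge r(2d)^{q+1}d^{2b+1}.
\]
Then $U(f)$ is $q$-connected.
\end{theorem}
\begin{proof}
We argue by induction on $q$, for all fields and all systems at once. The case $q=-1$ is trivial. Assume the statement for $q$, and let $f$ satisfy $\rho(f)\ge r(2d)^{q+2}d^{2b+1}$. By induction, $U=U(f)$ is $q$-connected. The rank is stable under field extensions, so it suffices to show that $H^{q,j}(U/F)=0$ for $j\le b$.

If all the $f_i$ are linear, then $U\simeq\A^{n-r}\setminus\{0\}$ with $n-r>b$, and we are done. So assume that some $d_i$ is at least $2$. The differentials $df_i$ are then dependent at the origin. Thus $U$ is precisely the set of zeros of $f$ at which they are independent.

We first reduce to the case where $U$ has a rational point. Let $W\subset V$ be a general subspace of dimension $\rho(f)$. It meets $S(f)$ only at the origin. By Bertini's theorem, $f$ defines a smooth complete intersection $X\subset\PP(W)$. Since $\dim\PP(W)\ge rd^{2b+1}$, Proposition \ref{prop:inj} allows us to replace $F$ by $F(X)$. The generic point of $X$ then lifts to a rational point $u$ of $U$.

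The point $u$ splits the sequence \eqref{les}. It identifies $H^{q,j}(U/F)$ with the group of classes $\xi\in H^{q,j}(U)$ such that $u^*\xi=0$. Let $\xi$ be such a class.

Let $B$ be as in Lemma \ref{lem:rank}, and put
\[
T=(U\times U)\setminus B,\qquad P=\{(x,z,y)\mid(x,z)\in T,\ y\in U(g_{x,z})\}.
\]
By the Jacobian criterion, the projection $P\to T$ is smooth. Its fibers are the varieties $U(g_{x,z})$. Since $b\ge1$ and $d\ge2$, we have $d^{2b+1}\ge2d+1+b$. Hence, for $(x,z)\in T$,
\[
\rho(g_{x,z})\ge r(2d)^{q+2}d^{2b+1}-rd^{2b+1}\ge(2d-1)r\,(2d)^{q+1}d^{2b+1}.
\]
By induction, all the fibers of $P\to T$ are $q$-connected. The complement of $T$ in $U\times U$ has codimension greater than $b$. Lemma \ref{lem:fib}(2) therefore shows that the map
\begin{equation}\label{injP}
H^{q,j}(U\times U)=H^{q,j}(T)\longrightarrow H^{q,j}(P)
\end{equation}
is injective.

Let $(x,z,y)$ be a geometric point of $P$, and let $s$ be a scalar. By \eqref{taylor}, $sx+y$ is a zero of $f$, and
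\[
df_i(sx+y)=df_i(y)+\sum_{k=1}^{d_i-1}s^k\,d_yf_{i,k}(x;y).
\]
The covectors on the right, taken for all $i$ and $k$, are linearly independent because $y\notin S(g_{x,z})$. So the $df_i(sx+y)$ are independent, which means that $sx+y\in U$. Since $x\in U$ and $U$ is stable under nonzero scalars, we obtain a morphism
\[
P\times\A^1\longrightarrow U,\qquad(x,z,y,t)\longmapsto(1-t)x+ty.
\]
The projections $x,y\colon P\to U$ are thus $\A^1$-homotopic. By symmetry, so are the projections $z$ and $y$. It follows that $\mathrm{pr}_1^*\xi-\mathrm{pr}_2^*\xi$ lies in the kernel of \eqref{injP}, so it vanishes on $U\times U$. Restricting to $U\times\{u\}$, we get $\xi=0$.
\end{proof}

\section{Proofs of the main statements}
\subsection{Proof of Theorem \ref{thmA}}
A complex of abelian groups is acyclic if it becomes acyclic after derived tensor product with $\Q$ and with each $\Z/p$. We apply this to the cone of the restriction map. It suffices to prove the theorem with coefficients in $\Z/p$, for every prime $p$, and with coefficients in $\Q$.

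We begin with $\Z/p$. Let $f$ be the system on $V=F^{N+1}$ that defines $X$. As $X$ is smooth, the cone $S(f)$ meets the zero set of $f$ only at the origin. Hence $\dim S(f)\le r$, and \eqref{bound} gives
\[
\rho(f)\ge N+1-r\ge r(2d)^{2b+2}d^{2b+1}.
\]
By Theorem \ref{thm:conn}, the punctured affine cone $U=U(f)$ over $X$ is $(2b+1)$-connected. So
\[
H^{a,j}(V\setminus\{0\})=H^{a,j}(F)\longrightarrow H^{a,j}(U)
\]
is an isomorphism for all $a$ and all $j\le b$. The $\mathbb G_m$-torsor $U\to X$ has a Gysin sequence
\begin{equation}\label{gysin}
\cdots\to H^{a-2,j-1}(X)\stackrel{h}{\longrightarrow}H^{a,j}(X)\to H^{a,j}(U)\to H^{a-1,j-1}(X)\to\cdots.
\end{equation}
It receives a map from the Gysin sequence of $V\setminus\{0\}\to\PP^N$. By the five lemma and induction on $j$, the map $H^{a,j}(\PP^N)\to H^{a,j}(X)$ is an isomorphism for $j\le b$.

The rational case follows from known results, and we recall the argument. Put $n=\dim X$ and $l_i=h^{n-i}/\deg X$. By \cite{ELV97}, over an algebraically closed field one has $\CH_i(X)\otimes\Q=\Q\,l_i$ for $i\le b$, provided that
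\[
N\ge b+1+\sum_{k=1}^r\binom{b+d_k}{b+1}.
\]
This inequality follows from \eqref{bound}, since each binomial coefficient is at most $d^{b+1}$. Scalar extension is injective on rational Chow groups. So $\CH_i(X_E)\otimes\Q=\Q\,l_i$ for $i\le b$ and every extension $E/F$.

We now decompose the diagonal as in \cite{BS83} and \cite{Par94}. Let $Z\subset X$ be closed of codimension at least $i$, where $i\le b$. An $n$-cycle on $Z\times X$ restricts to a multiple of $l_i$ over each point of $Z$ of codimension $i$ in $X$. Subtracting these multiples for $i=0,\dots,b$ in turn, we get
\[
[\Delta_X]=\sum_{i=0}^b\gamma_i\times l_i+\Gamma\quad\text{in }\CH^n(X\times X)\otimes\Q.
\]
Here $\gamma_i\in\CH^i(X)\otimes\Q$, and $\Gamma$ is supported on $Z\times X$ for some $Z$ of codimension greater than $b$.

Let $\xi\in H^{a,j}(X,\Q)$ with $j\le b$. The class $\mathrm{pr}_{1*}(\Gamma\cdot\mathrm{pr}_2^*\xi)$ vanishes on $X\setminus Z$, so it is zero. Writing $\pi$ for the structure morphism of $X$, we obtain
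\[
\xi=\sum_i\gamma_i\cdot\pi^*\pi_*(l_i\xi).
\]
The class $\pi_*(l_ih^k)$ is $1$ if $i=k$ and $0$ otherwise. Taking $\xi=h^i$ gives $\gamma_i=h^i$. It follows that $H^{a,j}(X,\Q)=\bigoplus_{i\le j}H^{a-2i,j-i}(F,\Q)\,h^i$, which is $H^{a,j}(\PP^N,\Q)$. \qed

\subsection{Proof of Theorem \ref{thmB}}
Put $\mu=\mu_\ell^{\otimes(n-1)}$. Let $Y$ be smooth, projective and irreducible. By Bloch--Ogus theory \cite{BO74}, $H^n_\nr(F(Y)/F,\mu)$ is the group of global sections of $R^n\alpha_*\mu$. The isomorphism \eqref{BL} in weight $n-1$ therefore gives an exact sequence, functorial in $Y$:
\begin{multline*}
H^{n,n-1}(Y,\Z/\ell)\to H^n_\et(Y,\mu)\to H^n_\nr(F(Y)/F,\mu)\\
\to H^{n+1,n-1}(Y,\Z/\ell)\to H^{n+1}_\et(Y,\mu).
\end{multline*}
We compare the sequences for $Y=\PP^N$ and $Y=X$. Since $n-1\le b$, restriction is an isomorphism on the two motivic terms by Theorem \ref{thmA}. Since $n+1<\dim X$, it is an isomorphism on the two \'etale terms, by the weak Lefschetz theorem and the Hochschild--Serre spectral sequence. By the five lemma, it is an isomorphism on the middle term. For $\PP^N$, that term is $H^n(F,\mu)$. \qed

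\begin{remark}\label{rem:sharp}
Let $b\ge2$, and let $X\subset\PP^N$ be the quadric of an anisotropic $(b+1)$-fold Pfister form, so that $N=2^{b+1}-1$. The corresponding symbol is a nonzero element of $H^{b+1}(F,\Z/2)$ that vanishes over $F(X)$. So the conclusion of Theorem \ref{thmB} fails for $X$. Since $b+2<\dim X$, the preceding proof shows that the conclusion of Theorem \ref{thmA} fails too. Thus \eqref{bound} cannot be replaced by a bound that is polynomial in $b$ for fixed $d$, although the rational statement holds with such a bound.
\end{remark}

\subsection{A consequence}
The fields used in \cite{Bar14} come from Merkurjev's towers of function fields of quadrics. Our results give control of analogous towers for equations of all degrees.

\begin{corollary}
Let $F$ be a field of characteristic $0$ and let $b\ge1$. There is an extension $\mathbb M/F$ with the following properties.
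\begin{enumerate}
\item For all $r\ge1$ and $d\ge2$, every complete intersection over $\mathbb M$ that satisfies the hypotheses of Theorem \ref{thmA} has a rational point.
\item The map $H^n(F,\mu_\ell^{\otimes(n-1)})\to H^n(\mathbb M,\mu_\ell^{\otimes(n-1)})$ is injective for all $\ell$ and $1\le n\le b+1$.
\item The map $\CH^i(Y)\to\CH^i(Y_{\mathbb M})$ is surjective for every smooth $F$-variety $Y$ and every $i\le b$.
\end{enumerate}
\end{corollary}
\begin{proof}
Put $F_0=F$. Let $F_{k+1}$ be the free composite of the function fields of all the complete intersections over $F_k$ that satisfy the hypotheses of Theorem \ref{thmA}. The field $\mathbb M=\bigcup_kF_k$ has property (1).

Properties (2) and (3) pass to towers and to directed unions. So it suffices to check them for a single extension $F(X)/F$. Property (2) is then part of Theorem \ref{thmB}. For (3), let $U$ be the punctured cone over $X$. By Theorem \ref{thmA} and the integral version of \eqref{gysin}, the map $H^{a,j}(E,\Z)\to H^{a,j}(U_E,\Z)$ is an isomorphism for $j\le b$ and every $E/F$. The integral version of \eqref{ss} then gives $\CH^i(Y)\simeq\CH^i(Y\times U)$. This group surjects onto $\CH^i(Y_{F(U)})$. The latter equals $\CH^i(Y_{F(X)})$, because $F(U)/F(X)$ is purely transcendental.
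\end{proof}

\end{document}
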